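\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The competitive ratio of convex body chasing\\ over a finite horizon via L1-randomization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

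\begin{abstract}
We study convex body chasing with $T$ requests in a $d$-dimensional normed space. For unbounded $T$ the competitive ratio is now known to be of order $d$ in every norm, but the instances showing this are superexponentially long. We determine the ratio in $\ell_p^d$, for all $p\in[1,\infty]$ and all $T\ge d$, up to a factor $O(\sqrt{\log d})$: it equals $\min\{d,\,d^{1-1/r}(\log T)^{1/r}\}$ with $r=\max(p,2)$. In $\ell_1^d$ this lowers the best upper bound from $d$ to $O(\sqrt{d\log T})$. In Euclidean space it shows that the known $O(\sqrt{d\log T})$ bound is nearly optimal at every horizon up to $e^d$. For an arbitrary norm and polynomially many requests, we show that the ratio is, up to polylogarithmic factors, the maximum of $\sqrt{\dim Y}\vr(Y)$ over subspaces $Y$, where $\vr$ is the volume ratio. The same formula holds for any number of nested requests. Our algorithm averages the gradient of the conjugate work function under a randomization adapted from zero-order optimization.
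\end{abstract}

\section{Introduction}

This paper is about convex body chasing, introduced by Friedman and Linial~\cite{FL}, in which a player has to visit convex sets that are revealed one at a time. It is a basic problem of competitive analysis, see \cite{ABCGL,BLLS,BKLLS,AGGT,Sellke,BBLS,Chr} and the references there.

Let $X=(\R^d,\|\cdot\|)$ with $d\ge2$. The player starts at $x_0=0$. In round $t=1,\dots,T$ the adversary reveals a nonempty closed convex set $K_t$, and the player moves to some $x_t\in K_t$. The total cost is
\[
\sum_{t=1}^T\big(\|x_t-x_{t-1}\|+f_t(x_t)\big),
\]
where $f_t=0$ on $K_t$ and $f_t=+\infty$ elsewhere. In convex \emph{function} chasing, $f_t$ is instead a convex function from $\R^d$ to $[0,\infty)$. An algorithm is $R$-competitive if its cost never exceeds $R\cdot\OPT$, where $\OPT$ is the least cost in hindsight. We write $\CR_T(X)$ for the infimum of such $R$ for body chasing with at most $T$ requests. It suffices to consider deterministic algorithms, since the mean of a random path is feasible and costs no more.

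Sellke~\cite{Sellke} proved that both problems admit a $(d+1)$-competitive algorithm in every norm. Christianson~\cite{Chr} recently proved that $\sup_T\CR_T(X)\ge cd$ in every norm, using instances of length $d^{\Theta(d)}$. These two results leave open what can be achieved on shorter sequences. In Euclidean space one has $\CR_T\le C\sqrt{d\log T}$ \cite{AGGT,Sellke}, but no lower bound with this growth was known. In $\ell_1^d$, the norm that measures recourse in dynamic algorithms~\cite{BBLS}, the known bounds were $\sqrt d$ and $d$ already for $T$ polynomial in $d$. We close both gaps up to logarithms in $d$.

Our starting point is an idea of Akhavan, Chzhen, Pontil and Tsybakov~\cite{ACPT} from zero-order optimization. They observed that the randomization in Stokes' formula is worth choosing for itself. Randomizing on the $\ell_1$-sphere produces a vector of signs, and its fluctuations can be controlled by passing to independent Laplace variables. The Steiner point used in chasing is also an instance of Stokes' formula, and we make the same change there.

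{\bf Contributions.} {\bf 1)} We give an algorithm with ratio $O(d^{1-1/r}(\log T)^{1/r})$ in $\ell_p^d$, where $r=\max(p,2)$. {\bf 2)} We prove a lower bound that matches it up to a factor $O((\log d)^{1/r})$ (Theorem~\ref{thm:lp}). {\bf 3)} For every norm, we identify the geometric parameter that determines the ratio at polynomial horizons up to polylogarithmic factors (Theorem~\ref{thm:gen}). {\bf 4)} We show that this parameter also governs nested chasing with no bound on the horizon (Theorem~\ref{thm:nest}). This disproves the conjecture in~\cite{BKLLS} that the bound obtained there is nearly tight in general normed spaces.

{\bf Notation.} The dual norm is $\|\cdot\|_*$, and $B$, $B_*$, $B_2^d$ are the closed unit balls of $\|\cdot\|$, $\|\cdot\|_*$, $\|\cdot\|_2$. We write $\wedge$ and $\vee$ for minimum and maximum, and $a_+=a\vee0$. Exponents $p,q$ are conjugate and $r=p\vee2$. The vector $G$ is standard Gaussian in $\R^d$. Logarithms are natural, and $c,C>0$ are absolute constants that may change from line to line. For an $m$-dimensional subspace $Y$, the volume ratio is $\vr(Y)=(\vol(B\cap Y)/\vol(\mathcal E))^{1/m}$, where $\mathcal E$ is the ellipsoid of largest volume in $B\cap Y$. We set
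\[
\sv(X)=\sup_{\{0\}\ne Y\subseteq X}\sqrt{\dim Y}\,\vr(Y),\qquad
\sg(X)=\min\big\{\E\|AG\|_*:\ A\in\R^{d\times d},\ B_*\subseteq AB_2^d\big\}.
\]
The minimum exists because the constraint is closed and the objective is a norm of $A$. Both quantities are invariant under linear isometries. Also $\sv(X)\ge\sqrt d$ and $\sg(X)\ge\E\|G\|_2\ge c\sqrt d$.

\section{The algorithm}

For $\|u\|_*<1$ define the conjugate work function by $\Phi_0=0$ and
\begin{equation}\label{eq:Phi}
\Phi_t(u)=\min_{y_1,\dots,y_t}\Big\{\sum_{i=1}^t\big(\|y_i-y_{i-1}\|+f_i(y_i)\big)-\ip{u}{y_t}\Big\},\qquad y_0=0 .
\end{equation}
Fix a random vector $V\in\R^d$, a number $a>0$ and an integer $k\ge2$. Let $\rho_1$ be the density of $V/(4a)$, and let $U$ have density
\begin{equation}\label{eq:rho}
\rho=Z^{-1}\rho_1\chi^k,\qquad \chi(u)=1\wedge(2-4\|u\|_*)_+,\qquad Z=\int\rho_1\chi^k .
\end{equation}
Thus $U\in\frac12B_*$. The method is given in Algorithm~\ref{alg}.

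\begin{algorithm}[h]
\DontPrintSemicolon
\caption{Randomized-gradient Steiner point}\label{alg}
\KwIn{the law of $V$ and parameters $a$, $k$, which define $U$ by \eqref{eq:rho}}
\For{$t=1,\dots,T$}{
receive $f_t$ and form $\Phi_t$ by \eqref{eq:Phi}\;
move to $x_t=-\E[\nabla\Phi_t(U)]$\;}
\end{algorithm}

{\bf Intuition behind the randomization.} Taking $U$ uniform on $B_*$ gives the functional Steiner point of~\cite{Sellke}. By Stokes' formula, its displacement is $d$ times an average of normal vectors of $B_*$, weighted by $\Phi_{t-1}-\Phi_t$. To beat the factor $d$, these vectors have to cancel. For $X=\ell_1^d$ the normals are the vectors $\pm e_i$, and different coordinate vectors do not cancel at all in $\ell_1$.

For a vector $V$ with independent coordinates of density $e^{-2|w|}$, the formula becomes
\[
\E[\nabla F(V)]=2\,\E[F(V)\sign(V)] .
\]
This is the identity behind the estimator of~\cite{ACPT}, averaged over the radius of the $\ell_1$-sphere. Random sign vectors do cancel, in every direction, unless the weight sits on an event of very small probability. With few rounds, such weights contribute little in total.

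{\bf Computational aspects.} The vector $-\nabla\Phi_t(u)$ is the endpoint of a solution of the convex program~\eqref{eq:Phi}. We treat the expectation as exact and make no claim about running time.

\section{Assumptions}

We require the following of the randomization.

\begin{assumption}\label{ass}
The vector $V$ has a positive, locally Lipschitz density $\rho_0$. With $\xi=\nabla\log\rho_0(V)$, and for some $b>0$:
\begin{enumerate}
\item $\Prob(\|V\|_*\le a)\ge e^{-k}$;
\item $\E|\ip{s}{\xi}|^k\le b^k$ for all $s\in B_*$.
\end{enumerate}
\end{assumption}

We use two choices of $V$.

\begin{example}\label{ex:lap}
Let $X=\ell_p^d$, $2\le k\le d$ and $\lambda=(d/k)^{(1/2-1/q)_+}\ge1$. Let $V$ have independent coordinates with density proportional to
\[
\varphi(w)=\begin{cases}(1-|w|)^2&\text{if }|w|\le1-1/\lambda,\\
\lambda^{-2}e^{-2\lambda(|w|-1+1/\lambda)}&\text{otherwise.}\end{cases}
\]
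\end{example}

For $p\ge2$ we have $\lambda=1$, and $V$ is exactly the Laplace vector above. For $p<2$ the Laplace tails are made steeper, so that $V$ fits into a dual ball that is closer to a cube. Lemma~\ref{lem:score} below verifies Assumption~\ref{ass}.

\begin{example}\label{ex:gauss}
Let $X$ be arbitrary and $V=AG$, where $A$ attains $\sg(X)$. Then $\ip{s}{\xi}=-\ip{A^{-1}s}{G}$, and $\|A^{-1}s\|_2\le1$ for $s\in B_*$. Together with Markov's inequality, this gives Assumption~\ref{ass} with $a=2\sg(X)$ and $b=\sqrt k$, for every $k\ge2$.
\end{example}

\section{Bounds on the competitive ratio}

Our first result covers all $\ell_p$-norms and all horizons $T\ge d$. Throughout this section the upper bounds also hold for convex function chasing.

\begin{theorem}\label{thm:lp}
For all $p\in[1,\infty]$ and $T\ge d\ge2$, with $r=p\vee2$,
\[
c\,d\Big(1\wedge\frac{\log T}{d\log d}\Big)^{1/r}\ \le\ \CR_T(\ell_p^d)\ \le\ C\,d\Big(1\wedge\frac{\log T}{d}\Big)^{1/r}.
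\]
\end{theorem}

The second result makes no assumption on the norm.

\begin{theorem}\label{thm:gen}
For every $d$-dimensional normed space $X$ and all $T\ge d\ge2$,
\[
c\,\sv(X)\ \le\ \CR_T(X)\ \le\ C\,\sg(X)\sqrt{\log T},\qquad\text{and}\qquad \sg(X)\le C\,\sv(X)(\log d)^{5/2}.
\]
Moreover, $\CR_T(X)\ge c\,\big(d\wedge\sqrt{d\log T/\log d}\,\big)$.
\end{theorem}

{\bf Comparison to the best known bounds.} We single out two consequences.

\begin{corollary}\label{cor:1}
If $1\le p\le2$ and $d\le T\le e^d$, then $c\sqrt{d\log T/\log d}\le\CR_T(\ell_p^d)\le C\sqrt{d\log T}$.
\end{corollary}

By comparison of norms, the theorems of \cite{AGGT,Sellke} give an upper bound of order $d\wedge d^{1/p}\sqrt{\log T}$ for $p<2$, which is $d$ when $p=1$. For $p>2$ they give $d\wedge d^{1-1/p}\sqrt{\log T}$. This reaches $d$ at $\log T=d^{2/p}$, whereas Theorem~\ref{thm:lp} is sublinear for every fixed $p<\infty$ as long as $\log T=o(d)$.

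The previous lower bounds were of order $d^{1-1/r}$ \cite{FL,BKLLS} and $d\wedge(\log T/\log\log T)$, the latter by running the instance of~\cite{Chr} in a subspace. In Euclidean space with $\log T=\sqrt d$, for example, the ratio was known to lie between $d^{1/2}$ and $d^{3/4}$. Corollary~\ref{cor:1} shows that the exponent is $3/4$.

\begin{corollary}\label{cor:2}
Let $T\ge d$. If $B$ is a polytope with $M$ vertices, then $\CR_T(X)\le C\sqrt{d\log M\log T}$. If $X$ is the space of $n\times n$ matrices with the nuclear norm, then $\CR_T(X)\le Cn\sqrt{\log T}$.
\end{corollary}

In the first case, John's theorem gives $A$ with $B_*\subseteq AB_2^d\subseteq\sqrt d\,B_*$. Then $\|AG\|_*$ is a maximum of $M$ centered Gaussians of variance at most $d$, so $\sg(X)\le\sqrt{2d\log M}$. In the second case, $A=\sqrt n\,I$ gives $\sg(X)\le2n$. The first case includes the earth mover norm over any metric space with $d+1$ points, where $M\le d(d+1)$.

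\section{Nested requests}

Let $\CR^{\rm nest}(X)$ be the optimal ratio over sequences $K_1\supseteq K_2\supseteq\cdots$ of any length. For such requests the dependence on the horizon can be removed.

\begin{theorem}\label{thm:nest}
For every normed space $X$ of dimension $d\ge2$,
\[
c\,\sv(X)\ \le\ \CR^{\rm nest}(X)\ \le\ C\,\sg(X)\sqrt{\log d}.
\]
In particular, $\CR^{\rm nest}(X)\le C\,\sv(X)(\log d)^3$.
\end{theorem}

Bubeck, Klartag, Lee, Li and Sellke~\cite{BKLLS} proved $\CR^{\rm nest}(X)\le C\sqrt{dD\log d}$, where $D$ is the least range on $B$ of a $1$-strongly convex function. They conjectured that this is nearly tight in general. Consider the norm $\|x'\|_\infty\vee\|x''\|_2$ on $\R^m\times\R^{d-m}$ with $m=\lfloor\sqrt d\rfloor$. A $1$-strongly convex function increases by at least $1/2$ along one of the two steps $\pm e_i$, so $D\ge m/2$ and $\sqrt{dD}\ge cd^{3/4}$. On the other hand, $A=I$ gives $\sg(X)\le2\sqrt d$, so the true ratio is $O(\sqrt{d\log d})$.

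\section{Elements of proofs}

Here we analyze Algorithm~\ref{alg}. The lower bounds, the comparison of $\sg$ with $\sv$ and the deduction of the theorems are in the appendix.

\subsection{Movement and smoothing lemma}

\begin{lemma}[Smoothing lemma]\label{lem:smooth}
Let Assumption~\ref{ass} hold and set $\Lambda=4e(ab+k)$. Let $F_0\le F_1\le\dots\le F_n\le F_0+M$ be Lipschitz functions on $\frac12B_*$. Then
\[
\sum_{j=1}^n\big\|\E\nabla F_j(U)-\E\nabla F_{j-1}(U)\big\|\le\Lambda\,n^{1/k}M .
\]
\end{lemma}

\begin{proof}
Since $\chi=1$ on $\frac14B_*$, we have $Z\ge e^{-k}$. Fix $s\in B_*$ and let $\partial_s$ be the derivative along $s$. As $|\partial_s\chi|\le4$ and $\chi\le1$, almost everywhere on $\{\rho>0\}$ we have
\[
|\partial_s\log\rho|\le\chi^{-1}\big(|\partial_s\log\rho_1|+4k\big).
\]
After raising this to the power $k$, the factor $\chi^{-k}$ cancels against the factor $\chi^k$ in $\rho$. Hence
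\[
\big(\E|\partial_s\log\rho(U)|^k\big)^{1/k}\le Z^{-1/k}(4ab+4k)\le\Lambda .
\]
Put $\Delta_j=F_j-F_{j-1}\in[0,M]$. The function $\Delta_j\rho$, extended by zero, is Lipschitz with compact support, so $\int\partial_s(\Delta_j\rho)=0$. By H\"older's inequality,
\[
\ip{s}{\E\nabla\Delta_j(U)}=-\E[\Delta_j(U)\,\partial_s\log\rho(U)]\le\Lambda M^{1/k}\big(\E\Delta_j(U)\big)^{1-1/k}.
\]
Take the supremum over $s$ and sum over $j$. The result follows from $\sum_j\E\Delta_j(U)\le M$ and the concavity of $z\mapsto z^{1-1/k}$.
\end{proof}

\begin{lemma}\label{lem:alg}
Under Assumption~\ref{ass}, Algorithm~\ref{alg} is $(2+2\Lambda T^{1/k})$-competitive on $T$ requests, both for bodies and for functions.
\end{lemma}

\begin{proof}
The objective in \eqref{eq:Phi} is lower semicontinuous and at least $(1-\|u\|_*)\sum_i\|y_i-y_{i-1}\|$, so the minimum is attained. The function $\Phi_t$ is finite and concave on the interior of $B_*$, hence Lipschitz on $\frac12B_*$. Substituting an optimal offline path, whose endpoint has norm at most $\OPT$, gives $\Phi_T\le2\,\OPT$.

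Let $(y_i)$ attain $\Phi_t(u)$. Since $\|y_t-y_{t-1}\|\ge\ip{u}{y_t-y_{t-1}}$,
\[
\Phi_t(u)\ge\Phi_{t-1}(u)+f_t(y_t).
\]
In particular, $\Phi_t$ is nondecreasing in $t$, and Lemma~\ref{lem:smooth} bounds the movement by $2\Lambda T^{1/k}\OPT$. Furthermore, $-y_t$ is a supergradient of $\Phi_t$ at $u$, so $y_t=-\nabla\Phi_t(u)$ for almost every $u$. Jensen's inequality gives
\[
f_t(x_t)\le\E[\Phi_t(U)-\Phi_{t-1}(U)] .
\]
For bodies this shows that $x_t\in K_t$. For functions it gives $\sum_tf_t(x_t)\le2\,\OPT$.
\end{proof}

\subsection{Moments under the Laplace type randomization}

\begin{lemma}\label{lem:score}
In Example~\ref{ex:lap}, Assumption~\ref{ass} holds with $a=5d^{1/q}$ and $b=C\lambda k^{1/p}$. Consequently $ab+k\le Cd^{1-1/r}k^{1/r}$.
\end{lemma}

\begin{proof}
Beyond $1-1/\lambda$ the density is exponential, so $\Prob(|V_1|>1+w)\le e^{-2\lambda w}$ for $w\ge0$. If $q\le4$, then $(\E|V_1|^q)^{1/q}\le1+24^{1/4}/2<5/2$, and Markov's inequality gives $\Prob(\|V\|_q\le a)\ge1/2\ge e^{-k}$. If $q>4$, then $\lambda\ge(d/k)^{1/4}$ and
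\[
\Prob(|V_1|>5)\le e^{-8\lambda}\le(e\lambda)^{-8}\le k/(2d).
\]
In this case $\Prob(\|V\|_q\le a)\ge\Prob(\|V\|_\infty\le5)\ge(1-k/(2d))^d\ge e^{-k}$. This proves condition~1.

The coordinates of $\xi$ are independent, symmetric and bounded by $2\lambda$. Since
\[
\int_0^\infty\varphi=\frac{1-\lambda^{-3}}3+\frac{\lambda^{-3}}2\ge\frac13,\qquad
\int_0^\infty\frac{(\varphi')^2}{\varphi}=4\Big(1-\frac1\lambda\Big)+\frac2\lambda\le4,
\]
their variance is at most $12$, whatever the value of $\lambda$. Let $\|s\|_q\le1$ and write $s=s'+s''$, where $s'$ keeps $k$ coordinates of largest modulus. Then
\[
\|s'\|_1\le k^{1/p},\qquad\|s''\|_\infty\le k^{-1/q},\qquad\|s''\|_2\le\lambda k^{1/2-1/q}.
\]
The last bound follows from $\|s''\|_2^2\le\|s''\|_\infty^{2-q}$ if $q<2$, and from $\|s\|_2\le d^{1/2-1/q}$ if $q\ge2$. We bound $\ip{s'}{\xi}$ pointwise and $\ip{s''}{\xi}$ by Bernstein's inequality in moment form \cite[Chapter~2]{BLM}:
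\[
\big(\E|\ip{s}{\xi}|^k\big)^{1/k}\le2\lambda\|s'\|_1+C\big(\sqrt k\,\|s''\|_2+k\lambda\|s''\|_\infty\big)\le C\lambda k^{1/p}.
\]
Finally, $d^{1/q}\lambda k^{1/p}=d^{1-1/r}k^{1/r}\ge k$.
\end{proof}

\section{Discussion and comparison to prior work}

The conjugate work function and its Steiner point are due to Sellke~\cite{Sellke}; see also~\cite{AGGT}. Trading the horizon against concentration, as in Lemma~\ref{lem:smooth}, goes back to~\cite{BKLLS}. Sellke noted that this argument extends to other norms whenever a suitable concentration bound is available. We obtain such a bound by changing the measure, as in~\cite{ACPT}. That paper needs a variance and derives a Poincar\'e inequality from the product structure. We need moments of order $\log T$ and use Bernstein's inequality instead. The boundedness of the signs is what gives $(\log T)^{1/p}$ for $p>2$, where a Gaussian gives $\sqrt{\log T}$. Steiner points with respect to general measures were studied in set-valued analysis~\cite{Den}.

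The recursive lower bound gains, at each level, the deviation of a random walk. This mechanism is due to Bubeck, Coester and Rabani~\cite{BCR}. It was brought to convex body chasing by Christianson~\cite{Chr}, who also used Milman's theorem to pass to general norms. The new feature of our instance is that each level uses many coordinates. The online player pays for them one at a time, while the offline player prepares them together. The position that defines $\sg(X)$, and optimality conditions of the kind used in Lemma~\ref{lem:gv}, come from Giannopoulos, Milman and Rudelson~\cite{GMR}. Volume ratios play a related role for random partitions in the work of Naor~\cite{Naor}. Weighted centroids of padded bodies, which enter the proof of Theorem~\ref{thm:nest}, appear in~\cite{BKLLS}.

Two gaps remain. In Theorem~\ref{thm:lp} the bounds differ by a factor of up to $(\log d)^{1/r}$, and we do not know which is sharp. In Theorem~\ref{thm:gen} they differ by up to $(\log d)^{5/2}\sqrt{\log T}$. For a general norm, the ratio is therefore determined up to powers of $\log d$ when $T$ is quasi-polynomial in $d$, but not at all longer horizons.

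\appendix
\begin{center}{\Large\bf Supplementary Material}\end{center}

Appendix~\ref{app:long} constructs the hard instance for long horizons. Appendix~\ref{app:vr} treats the volume ratio. Appendix~\ref{app:thm} proves Theorems~\ref{thm:lp}--\ref{thm:nest}.

\section{A lower bound for long horizons}\label{app:long}

\begin{lemma}\label{lem:long}
For all integers $k,m\ge1$ and all $p\in[1,\infty]$ there is $N\le(8m(k+11)^3)^k$ such that
\[
\CR_N(\ell_p^{2km})\ge k\,m^{1/q}/2304 .
\]
\end{lemma}

\begin{proof}
{\bf The instance.} Index the coordinates by triples $(h,\epsilon,i)$ with $0\le h<k$, $\epsilon\in\{0,1\}$ and $1\le i\le m$. The coordinates with first index $h$ form \emph{block} $h$. Set
\[
L=8(k+11),\quad n_0=1,\quad n_h=\Big\lfloor\frac{h+11}{12}\Big\rfloor^2\ (h\ge1),\quad T_0=1,\quad T_{h+1}=Lmn_hT_h .
\]
Then $N=T_k$ satisfies the stated bound. For $0\le h\le k$, split $\{1,\dots,N\}$ into consecutive intervals of length $T_h$, called intervals of \emph{level} $h$. Each interval of level $h+1$ is divided into $L$ consecutive \emph{phases}, each phase into $m$ consecutive \emph{bursts}, and each burst consists of $n_h$ intervals of level $h$.

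An interval $J$ of level $h<k$ that lies in burst $i$ of phase $l$ receives the basis vector $e_J=e_{(h,\,l\bmod2,\,i)}$ and a uniform sign $\sigma_J$. All signs are independent. Let $J_h(t)$ be the interval of level $h$ that contains $t$, and put
\[
\nu_t^{h}=\sum_{j<h}\frac{\sigma_{J_j(t)}}{T_j}\,e_{J_j(t)},\qquad K_t=\{x:\ip{\nu_t^k}{x}=1\}.
\]

{\bf The online cost.} Let $\mathcal F_t$ be generated by the signs of the intervals that begin no later than $t$. The point $x_t$ of any online algorithm is $\mathcal F_t$-measurable. Set $\theta_{N+1}=0$ and
\[
\theta_t=\sum_{h<k}\frac{\#\{t'\in J_h(t):t'\ge t\}}{T_h}\,\sigma_{J_h(t)}\,e_{J_h(t)} .
\]
Then $\|\theta_t\|_q\le k^{1/q}$. The sign of an interval that begins at $t+1$ has conditional mean zero, so $\theta_t-\E[\theta_{t+1}\mid\mathcal F_t]=\nu_t^k$. Summation by parts gives
\begin{equation}\label{eq:online}
k^{1/q}\,\E\sum_{t=1}^N\|x_t-x_{t-1}\|_p\ge\E\sum_{t=1}^N\ip{\theta_t-\theta_{t+1}}{x_t}=\E\sum_{t=1}^N\ip{\nu_t^k}{x_t}=N .
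\end{equation}

{\bf The offline cost.} Call a curve \emph{admissible} if each of its blocks moves with speed at most one in $\ell_p$. An admissible curve of duration $D$ has $\ell_p$-length at most $k^{1/p}D$. Put
\[
\beta_h=2304\,T_h\,m^{-1/q}/(h+11)^2 .
\]
We prove the following by induction on $h=1,\dots,k$.

\emph{Claim. For each interval $I$ of level $h$ there is an admissible curve $\gamma_I$, supported on the blocks below $h$, that starts and ends at $0$ and visits the hyperplanes $\{\ip{\nu_t^h}{y}=1\}$, $t\in I$, in order. The curve and its duration $D_I$ depend only on the signs of the intervals of level below $h$ inside $I$. Moreover, $\E D_I=\beta_h$ and $\Var D_I\le7\beta_h^2/L$.}

Let $h=1$. A phase has $m$ rounds, which use different coordinates. The point $\sum_J\sigma_Je_J$, summed over the phase, lies on all $m$ hyperplanes. Going there and back in each phase takes total time $2Lm^{1/p}$. We then wait at $0$ until time $\beta_1=16Lm^{1/p}$.

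Now let $I$ have level $h+1$, where $1\le h<k$. Write
\[
H=h+11,\qquad n=n_h,\qquad S=T_hm^{1/p},\qquad\mu=mn\beta_h .
\]
Since $H/24\le\sqrt n\le H/12$, we have $\mu=2304\,nS/H^2\ge4S$.

Let $\varepsilon_{l,i}\in\{\pm1\}$ be the sign of $\sum_J\sigma_J$ over the level-$h$ intervals in burst $i$ of phase $l$, with $\sign(0)=1$. Define
\[
w_l=\frac{T_h}2\sum_{i=1}^m\varepsilon_{l,i}\,e_{(h,\,l\bmod2,\,i)}\quad(1\le l\le L),\qquad w_0=w_{L+1}=0 .
\]
Thus $\|w_l\|_p\le S/2$. During phase $l$, block $h$ moves along the segment from $w_{l-1}+w_l$ to $w_l+w_{l+1}$. This needs time at most $S$, and the coordinates used in phase $l$ stay fixed. If $t\in J$, where $J$ is a level-$h$ interval in burst $i$ of this phase, the constraint $\ip{\nu_t^{h+1}}{y}=1$ therefore reads
\[
\ip{\nu_t^h}{y}=\phi_J,\qquad\text{where }\phi_J=1-\tfrac12\sigma_J\varepsilon_{l,i}\in\{\tfrac12,\tfrac32\}.
\]
At the same time, the lower blocks run through the curves $\gamma_J$ of the phase, each dilated by $\phi_J$ in space and time. This meets all the constraints in order and needs time $F_l=\sum_J\phi_JD_J$. Adding the moves from $0$ to $w_1$ and from $w_L$ to $0$, we obtain an admissible curve of duration
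\[
D'=S+\sum_{l=1}^L(F_l\vee S).
\]

The $F_l$ are independent. The $D_J$ are independent of each other and of the signs of level $h$. A sum of $n$ independent signs has mean absolute value at least $\sqrt n/2$ by Khintchine's inequality, so
\[
\E F_l\le\mu\Big(1-\frac1{4\sqrt n}\Big)\le\mu\Big(1-\frac3H\Big).
\]
The sum $\bar F_l=\sum_JD_J$ over the phase has mean $\mu$ and variance at most $7\mu^2/L$, and $\frac12\bar F_l\le F_l\le\frac32\bar F_l$. Chebyshev's inequality gives $\Prob(F_l<S)\le\Prob(\bar F_l<\mu/2)\le28/L$. Hence $\E(F_l\vee S)\le\E F_l+7\mu/L$. Since $L\ge8H$,
\[
\E D'\le L\mu\Big(1-\frac3H+\frac8L\Big)\le L\mu\Big(1-\frac2H\Big)\le L\mu\frac{H^2}{(H+1)^2}=\beta_{h+1}.
\]
Next, $\Var(F_l\vee S)\le\Var F_l\le\frac94\E\bar F_l^2\le\frac92\mu^2$. As $H\ge12$,
\[
\Var D'\le\frac92L\mu^2\le\frac92\Big(\frac{13}{12}\Big)^4\frac{\beta_{h+1}^2}{L}\le\frac{7\beta_{h+1}^2}{L}.
\]
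Waiting at $0$ for the deterministic time $\beta_{h+1}-\E D'$ completes the induction.

The claim with $h=k$ gives $\E\,\OPT\le k^{1/p}\beta_k\le2304\,k^{1/p-2}m^{-1/q}N$. Comparing with \eqref{eq:online} proves the lemma.
\end{proof}

\section{The volume ratio}\label{app:vr}

We use the bounds $2/\sqrt m\le\vol(B_2^m)^{1/m}\le\sqrt{2\pi e/m}$ and two classical results, both found in~\cite{Pis}.

\emph{John's theorem.} If $B_2^m$ is the ellipsoid of largest volume in the unit ball of a norm on $\R^m$, then $I=\sum_ic_iu_iu_i^\top$ for some $c_i>0$ and some $u_i$ whose Euclidean and dual norms equal one.

\emph{Pisier's inequality.} If $\dim X=d\ge2$ and $F:\R^d\to B$ is measurable, then the matrix $M=\E[F(G)G^\top]$ satisfies $\E\|MG\|\le C\log d$. This is the logarithmic bound on the Gaussian $K$-convexity constant.

\begin{lemma}\label{lem:vol}
Let $Y\subseteq X$ have dimension $m$. If an algorithm is $R$-competitive on all nested sequences of $m$ requests, then $R\ge e^{-3/2}\sqrt m\,\vr(Y)$.
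\end{lemma}

\begin{proof}
Identify $Y$ with $\R^m$ so that the largest ellipsoid in $B_Y=B\cap Y$ is $B_2^m$. In John's decomposition $\sum_ic_i=m$, and $\sum_ic_i\dist_2(u_i,E)^2=m-\dim E$ for each subspace $E$. Choosing greedily among the $u_i$, as in the Dvoretzky--Rogers lemma, we find $s_1,\dots,s_m$ of dual norm one with
\[
|\det(s_1,\dots,s_m)|\ge\sqrt{m!/m^m}\ge e^{-m/2}.
\]
For $y\in B_Y$ put $\eta_j=\ip{s_j}{y}$ and request $K_j=\{x\in B_Y:\ip{s_i}{x}=\eta_i\text{ for all }i\le j\}$. Then $\OPT\le1$. The number $\hat\eta_j=\ip{s_j}{x_{j-1}}$ depends only on $\eta_1,\dots,\eta_{j-1}$, and
\[
\sum_{j=1}^m|\eta_j-\hat\eta_j|\le\sum_{j=1}^m\|x_j-x_{j-1}\|\le R .
\]
A compact set of vectors $\eta$ that satisfy such an inequality has volume at most $(2R)^m/m!$. Indeed, its section at a given $\eta_1$ has the same property in dimension $m-1$ with $R-|\eta_1-\hat\eta_1|$ in place of $R$, so the bound follows by induction and Fubini's theorem. Applying it to the image of $B_Y$ and taking $m$-th roots gives $e^{-1/2}\vr(Y)\cdot2/\sqrt m\le2eR/m$.
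\end{proof}

\begin{lemma}\label{lem:gv}
For every $X$ of dimension $d\ge2$ we have $\sg(X)\le C\,\sv(X)(\log d)^{5/2}$.
\end{lemma}

\begin{proof}
Write $\sg=\sg(X)$ and change coordinates so that the minimum is attained at $A=I$. Thus $B_*\subseteq B_2^d$ and $\sg=\E\|G\|_*$. Let $F$ be the gradient of $\|\cdot\|_*$, which exists almost everywhere and lies in $B$. Put $M=\E[F(G)G^\top]$. By dominated convergence, $M$ is the gradient at $I$ of the convex function $A\mapsto\E\|AG\|_*$. This function is constant on orthogonal matrices, so $M$ is symmetric. Also $\tr M=\sg$.

Let $\mathcal S=\{s:\|s\|_*=\|s\|_2=1\}$. This set is compact. It is nonempty, since otherwise $A$ could be scaled down. We claim that
\begin{equation}\label{eq:contact}
\Sigma:=M/\sg\in\operatorname{conv}\{ss^\top:s\in\mathcal S\}.
\end{equation}
If not, a symmetric matrix $H$ strictly separates $\Sigma$ from this hull. All these matrices have trace one. After adding a multiple of $I$ to $H$, we may thus assume $\tr(HM)<0<s^\top Hs$ for all $s\in\mathcal S$. Uniformly over $\|s\|_*=1$,
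\[
\|(I+\varepsilon H)^{-1}s\|_2^2=\|s\|_2^2-2\varepsilon\,s^\top Hs+O(\varepsilon^2).
\]
On a neighborhood of $\mathcal S$, the quantity $s^\top Hs$ is bounded below by a positive number. Outside it, $\|s\|_2$ is bounded away from one. So $I+\varepsilon H$ is feasible for small $\varepsilon>0$. Its objective value is $\sg+\varepsilon\tr(HM)+o(\varepsilon)<\sg$, a contradiction. This proves \eqref{eq:contact}.

Let $\alpha_1\ge\dots\ge\alpha_d\ge0$ be the eigenvalues of $\Sigma$. They sum to one, so $m\alpha_m\ge1/(1+\log d)$ for some $m$. Let $Y$ be the span of the first $m$ eigenvectors, $P$ the orthogonal projection onto $Y$, and $\alpha=(\alpha_1\cdots\alpha_m)^{1/m}\ge\alpha_m$.

We first bound $\vol(B\cap Y)$ from below. By Jensen's and Pisier's inequalities,
\[
\E\|\Sigma PG\|\le\E\|\Sigma G\|\le C(\log d)/\sg .
\]
Hence $\Sigma PG$ lies in $(2C(\log d)/\sg)(B\cap Y)$ with probability at least $1/2$. Its density on $Y$ is at most $(\sqrt{2\pi}\,\alpha)^{-m}$. Therefore
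\[
\vol(B\cap Y)^{1/m}\ge c\,\alpha\,\sg/\log d .
\]
Next, write the largest ellipsoid in $B\cap Y$ as $\mathcal E=Q(B_2^d\cap Y)$ with $Q:Y\to Y$ linear. Then $\|Q^\top Ps\|_2\le1$ for all $s\in B_*$, and \eqref{eq:contact} gives $\tr(Q^\top\Sigma|_YQ)\le1$. By the arithmetic--geometric mean inequality, $|\det Q|^{2/m}\alpha\le1/m$. Thus $\vol(\mathcal E)^{1/m}\le C/(m\sqrt\alpha)$. Combining the two volume bounds,
\[
\sv(X)\ge\sqrt m\,\vr(Y)\ge c\,\frac{\sg\,(m\alpha)^{3/2}}{\log d}\ge c\,\frac{\sg}{(\log d)^{5/2}} .\qedhere
\]
\end{proof}

\section{Proofs of the theorems}\label{app:thm}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:lp} and~\ref{thm:gen}]
Let $k=1+\lceil\log T\rceil$, so that $2\le k\le C\log T$ and $T^{1/k}\le e$. If $k>d$, both claimed bounds are at least a constant multiple of $d$, and we use the $(d+1)$-competitive algorithm of~\cite{Sellke}. If $k\le d$, Lemma~\ref{lem:alg} gives the ratio $C(ab+k)$. For Example~\ref{ex:lap} this is at most $Cd^{1-1/r}k^{1/r}$ by Lemma~\ref{lem:score}. For Example~\ref{ex:gauss} it is at most $C\sg(X)\sqrt k$, because $\sqrt k\le\sqrt d\le C\sg(X)$. The comparison of $\sg$ with $\sv$ is Lemma~\ref{lem:gv}.
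\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:lp} and~\ref{thm:gen}]
Lemma~\ref{lem:vol} gives $\CR_T(X)\ge c\,\sv(X)$. Put $\kappa=d\wedge(\log T/\log d)$. We first show that
\begin{equation}\label{eq:kappa}
\CR_T(\ell_p^d)\ge c\,d^{1-1/p}\kappa^{1/p}.
\end{equation}
If $\kappa<15$, use the instance of~\cite{FL}. Its $j$-th request is the face of $[-1,1]^d$ that keeps the earlier constraints and fixes coordinate $j$ to whichever of $\pm1$ is farther from the player. The player pays at least $d$, and $\OPT\le d^{1/p}$.

If $\kappa\ge15$, take $k=\lfloor\kappa/15\rfloor\ge\kappa/30$ and $m=\lfloor d/(2k)\rfloor\ge d/(4k)$. Then $2km\le d$ and $(8m(k+11)^3)^k\le d^{15k}\le T$. Lemma~\ref{lem:long}, applied in a coordinate subspace, gives \eqref{eq:kappa}. This proves Theorem~\ref{thm:lp} for $p\ge2$.

Now let $X$ be arbitrary. By Milman's theorem~\cite{Mil}, there are subspaces $Y_0\subset Y\subseteq X$ such that $Y/Y_0$ has dimension $d'\ge d/2$ and is $C$-isomorphic to $\ell_2^{d'}$. Clearly $\CR_T(X)\ge\CR_T(Y)$. Also $\CR_T(Y)\ge\CR_T(Y/Y_0)$. To see this, replace requests in $Y/Y_0$ by their preimages. The offline cost is unchanged, since each increment lifts with the same norm, and projecting an online path does not increase its cost. Hence \eqref{eq:kappa} with $p=2$ in dimension $d'$ gives $\CR_T(X)\ge c\sqrt{d\kappa}$; if $d'=1$ this is trivial. This is the last assertion of Theorem~\ref{thm:gen}, and it contains the case $p<2$ of Theorem~\ref{thm:lp}.
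\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nest}]
The lower bound is Lemma~\ref{lem:vol}. For the upper bound it suffices, as in~\cite{ABCGL}, to serve nested requests contained in $B$ with total movement $C\sg(X)\sqrt{\log d}$. Indeed, once $0\notin K_t$, let $r_t$ be the least number $2^j$, $j\in\mathbb Z$, with $r_t\ge\dist(0,K_t)$. We serve $K_t\cap r_tB$ by the rescaled algorithm and restart from the origin whenever $r_t$ changes. The distinct values of $r_t$ sum to at most $4\,\OPT$.

So assume $K_t\subseteq B$. Let $U$ be given by Example~\ref{ex:gauss} with $k=\lceil\log(65d^4)\rceil$. Then $\Lambda\le C\sg(X)\sqrt{\log d}$. Set $\delta=2^{-d}$, $\tau=d^{-2}$, $\Omega_t=K_t+\delta B\subseteq2B$, and
\[
\Psi_t(u)=\tau\log\Big(\frac1{\vol(B)}\int_{\Omega_t}e^{\ip{u}{x}/\tau}\,dx\Big).
\]
These functions are smooth and nonincreasing in $t$. On $\frac12B_*$ we have $|\Psi_t|\le2$, because $|\ip{u}{x}|\le1$ and $2^{-d^2}\le\vol(\Omega_t)/\vol(B)\le2^d$. Let $\pi_{t,u}$ be the probability measure on $\Omega_t$ with density proportional to $e^{\ip{u}{x}/\tau}$, and let $\pi_t=\E\,\pi_{t,U}$. The point $z_t=\E\nabla\Psi_t(U)$ is the barycenter of $\pi_t$, so $z_t\in\Omega_t$. Divide time into epochs starting at $t_1=1,t_2,\dots,t_n$, where $t_{j+1}$ is the first $t>t_j$ with $z_{t_j}\notin\Omega_t$.

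{\bf There are few epochs.} Fix $t=t_j$ and $t'=t_{j+1}$. Choose an affine function $\ell$ with $\ell(z_t)=0$ and $\ell<0$ on $\Omega_{t'}$, and let $x^*$ maximize $\ell$ on $\Omega_t$. Since $\pi_t$ has a density and $\int\ell\,d\pi_t=0$, we have $\ell(x^*)>0$. With $\eta=\tau/8$, the map $x\mapsto(1-\eta)x+\eta x^*$ sends $\Omega_t$ into itself and moves each point by at most $4\eta$. For $u\in\frac12B_*$, the image of $\pi_{t,u}$ under this map is therefore at most $(1-\eta)^{-d}e^{2\eta/\tau}\pi_{t,u}\le2\pi_{t,u}$. So the image $\pi'$ of $\pi_t$ is at most $2\pi_t$, and
\[
\eta\,\ell(x^*)=\int\ell\,d\pi'\le2\int\ell_+\,d\pi_t\le2\,\ell(x^*)\,\pi_t(\Omega_t\setminus\Omega_{t'}).
\]
It follows that
\[
\E[\Psi_t(U)-\Psi_{t'}(U)]=-\tau\,\E\log\pi_{t,U}(\Omega_{t'})\ge\tau\,\pi_t(\Omega_t\setminus\Omega_{t'})\ge\frac{\tau\eta}2=\frac1{16d^4}.
\]
The total decrease is at most $4$. Hence $n\le65d^4$.

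{\bf The cost.} Lemma~\ref{lem:smooth}, applied to the functions $-\Psi_{t_j}$ with $M=4$, shows that the path $0,z_{t_1},\dots,z_{t_n}$ has length at most $2+4e\Lambda$. During epoch $j$ we run the $(d+1)$-competitive algorithm of~\cite{Sellke} from $z_{t_j}$. When the next epoch begins, we return to $z_{t_j}$ and go on to $z_{t_{j+1}}$; omitting these intermediate stops can only reduce the cost. The last request of epoch $j$ is within distance $\delta$ of $z_{t_j}$ and is contained in the earlier ones, so the offline cost of the epoch is at most $\delta$. All these excursions thus cost at most $2n(d+1)2^{-d}\le C$. The total is at most $C\sg(X)\sqrt{\log d}$, and Lemma~\ref{lem:gv} gives the last assertion.
\end{proof}

\end{document}
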